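\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[The Keller-Rubinstein-Sternberg problem for unprepared data]{Asymptotic limit of the Keller-Rubinstein-Sternberg problem for unprepared initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the vector-valued Allen-Cahn equation with a potential vanishing on two submanifolds, for smooth initial data independent of $\ve$. We prove that a transition layer with a universal profile forms in a time of order $\ve^2|\log\ve|$. If this one-dimensional profile relaxes to a minimal connection, the layer then moves by mean curvature. For potentials with symmetry we obtain the whole limit system: harmonic map heat flows in the bulk, with minimal pair and flux conditions on the interface. The hypotheses are verified for the concentric-sphere, matrix-valued and isotropic-nematic models, where convergence was known for prepared data.
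\end{abstract}
\maketitle

\section{Introduction}

Phase transitions with a vector order parameter are commonly modeled by a fast reaction coupled with diffusion. Rubinstein-Sternberg-Keller \cite{RSK1,RSK2} considered the problem
\begin{equation}\label{AC}
\pa_tu^\ve=\Delta u^\ve-\ve^{-2}f(u^\ve),\qquad u^\ve(\cdot,0)=g,\qquad f=\nabla F,
\end{equation}
where $u^\ve(x,t)\in\BR^n$, the potential $F\ge0$ vanishes on two submanifolds $N^\pm$, and $g$ is a smooth map that does not depend on $\ve$. We take $x\in\Omega=\mathbb T^m$, $m\ge2$. Their formal analysis has two stages. First, the reaction drives the solution to the wells and a thin layer is generated. Then the layer moves by mean curvature, and the solution follows the harmonic map heat flow on either side. With the interface conditions found later \cite{BS,LPW,FLWZ}, the expected limit is
\begin{equation}\label{KRS}
\begin{cases}
\pa_tu^\pm-\Delta u^\pm\perp T_{u^\pm}N^\pm,\quad u^\pm\in N^\pm&\text{in }\Omega_t^\pm,\\
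\text{normal velocity}=\text{mean curvature}&\text{on }\G_t,\\
(u^-,u^+)\in\CM&\text{on }\G_t,\\
(\pa_\nu u^-,-\pa_\nu u^+)\perp T_{(u^-,u^+)}\CM&\text{on }\G_t.
\end{cases}
\end{equation}
Here $\CM$ is the set of minimal pairs, defined below. The justification of this picture is the Keller-Rubinstein-Sternberg problem.

For the scalar equation both stages are well understood \cite{dMS,Chen,ESS,AHM,HLR}. These proofs rely on the comparison principle, which is not available for systems.

For wells of positive dimension, the known results concern the second stage. Bronsard-Stoth \cite{BS} treated radial solutions with two concentric circles as wells. Matched asymptotic expansions were used by Fei-Wang-Zhang-Zhang \cite{FWZZ} for the isotropic-nematic transition, by Fei-Lin-Wang-Zhang \cite{FLWZ} for the matrix-valued equation, and by Dong-Wang \cite{DW} for concentric spheres. In these three works the initial datum must agree with an approximate solution up to a high power of $\ve$. The modulated energy method of Fischer-Laux-Simon \cite{FLS} requires less. It was applied to the isotropic-nematic problem by Laux-Liu \cite{LL}, to potentials depending on the distance to the wells by Liu \cite{Liu}, and to the matrix-valued equation by X.~Wang \cite{XW1}. These authors assume that the initial energy exceeds the optimal interfacial energy by only $O(\ve)$. In contrast, the energy $\int\frac\ve2|\nabla g|^2+\frac1\ve F(g)$ of a fixed datum is of order $\ve^{-1}$. To our knowledge, the problem as posed in \eqref{AC} has remained open for all of these models.

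In this paper we treat both stages. Let $\Phi_\tau$ be the flow of $\dot u=-f(u)$, and let $\Phi_\infty$ be its limit as $\tau\to\infty$. We assume the following.
\begin{itemize}
\item[(F1)] $F\in C^\infty(\BR^n;[0,\infty))$ and $u\cdot f(u)>0$ for large $|u|$. The zero set of $F$ consists of two disjoint compact connected submanifolds $N^\pm$, and $\ker D^2F(q)=T_qN^\pm$ for $q\in N^\pm$.
\item[(F2)] $S$ is a finite disjoint union of compact submanifolds of critical points of $F$. For $p\in S$ we have $\ker D^2F(p)=T_pS$, the matrix $D^2F(p)$ has exactly one negative eigenvalue $-\lambda(p)$, counted with multiplicity, and the unstable curve of $p$ joins $N^-$ to $N^+$.
\end{itemize}
Points count as submanifolds, and $F$ may have other critical points. Let $\mu(p)\in(0,\infty]$ be the smallest positive eigenvalue of $D^2F(p)$, and put
\[
\alpha_*=\min\{1,\inf_S\mu/\lambda\}>0.
\]
Let $W^\pm$ and $W^0$ be the sets of points that flow to $N^\pm$ and to $S$. Then $W^0$ is a smooth hypersurface. We call $g\in C^\infty(\Omega;\BR^n)$ \emph{admissible} if it takes values in $W^-\cup W^0\cup W^+$ and is transversal to $W^0$. For such $g$ we set
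\[
\G_0=g^{-1}(W^0),\qquad \Omega_0^\pm=g^{-1}(W^\pm),\qquad u_0=\Phi_\infty\circ g\ \text{ on }\Omega_0^\pm.
\]
For the scalar equation, admissibility is the usual condition that $\nabla g\ne0$ on $\{g=0\}$.

We parametrize the unstable curve of $p$ by the smooth map $\beta_p:\BR\to\BR^n$ with
\[
\Phi_\tau(\beta_p(s))=\beta_p(e^{\lambda\tau}s),\quad \beta_p(0)=p,\quad|\beta_p'(0)|=1,\quad\beta_p(\pm\infty)=q^\pm(p)\in N^\pm.
\]
By Lemma \ref{le:profile} there is exactly one bounded solution $V_p(z,\tau)$ on $\BR\times\BR$ of
\begin{equation}\label{profile}
\pa_\tau V=\pa_z^2V-f(V),\qquad\sup_z|V(z,\tau)-\beta_p(ze^{\lambda\tau})|=O(e^{2\lambda\tau})\ \text{ as }\tau\to-\infty.
\end{equation}
We call it the \emph{generating profile}. It depends only on $F$ and $p$. Our first result shows that it describes the birth of the layer for every admissible datum.

\begin{theorem}[Generation of the interface]\label{th1}
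Assume {\rm(F1)}, {\rm(F2)}, and let $g$ be admissible. There exist $d_0>0$ and a positive continuous function $c_*$ on $\G_0$ with the following property. For $x_0\in\G_0$, let $\nu$ be the unit normal pointing into $\Omega_0^+$, and put
\[
p=\Phi_\infty(g(x_0)),\qquad \tau_\ve=\frac1{\lambda(p)}\log\frac1{c_*(x_0)\ve}.
\]
If $0<\alpha<\alpha_*$, $\tau_0>0$ and $\ve$ is small, then for $|z|\le d_0/\ve$ and $|\tau|\le\tau_0$,
\[
\big|u^\ve\big(x_0+\ve z\nu,\ \ve^2(\tau_\ve+\tau)\big)-V_p(z,\tau)\big|\le C\ve^\alpha(1+|z|)^\alpha,
\]
where $C$ is independent of $\ve$ and $x_0$.
\end{theorem}

The subsequent motion depends on the fate of $V_p$. Let $d_F$ be the distance for the length $\int\sqrt{2F(\gamma)}|\gamma'|$, and set
\[
\sigma=d_F(N^-,N^+),\qquad\psi(u)=\min\{\sigma,d_F(u,N^-)\},\qquad \CE_I(\gamma)=\int_I\tfrac12|\gamma'|^2+F(\gamma)\ud z.
\]
A \emph{minimal connection} is a curve $\gamma$ from $N^-$ to $N^+$ with $\CE_\BR(\gamma)=\sigma$. The set $\CM$ consists of the pairs $(\gamma(-\infty),\gamma(+\infty))$ of their ends. We use two relaxation conditions, of which the second implies the first.
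\begin{itemize}
\item[(R1)] For some $\kappa>0$, \ $\limsup_{\tau\to\infty}\sup_{p\in S}\CE_{\{|z|\le e^{\kappa\tau}\}}(V_p(\cdot,\tau))\le\sigma$.
\item[(R2)] There are minimal connections $\gamma_p$ such that $|V_p(z,\tau)-\gamma_p(z)|\le Ce^{-c\tau}$ for all $p\in S$, $z\in\BR$, $\tau\ge0$.
\end{itemize}
These conditions involve neither $g$, $m$ nor $\ve$. Proposition \ref{pr:static} derives (R2) from a condition on the ODE $\gamma''=f(\gamma)$.

Let $(\G_t)_{0\le t\le T}$ be a smooth mean curvature flow starting from $\G_0$, with phases $\Omega_t^\pm$ and signed distance $d$, positive in $\Omega_t^+$. Put $\xi=\eta(d)\nabla d$, with the cut-off function $\eta$ of Section \ref{sec:energy}. For a large constant $K$, define
\[
t_\ve=K\ve^2|\log\ve|,\qquad\tilde u^\ve(\cdot,t)=u^\ve(\cdot,t_\ve+t),
\]
and introduce the modulated energy
\begin{equation}\label{H}
H^\ve(t)=\int_\Omega h^\ve\ud x,\qquad h^\ve=\frac12|\nabla\tilde u^\ve|^2+\frac{F(\tilde u^\ve)}{\ve^2}-\frac1\ve\,\xi\cdot\nabla\psi(\tilde u^\ve)\ge0.
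\end{equation}

\begin{theorem}[Motion by mean curvature]\label{th2}
Assume {\rm(F1)}, {\rm(F2)}, and let $g$ be admissible.
\begin{itemize}
\item[(a)] If {\rm(R1)} holds, then $\tilde u^\ve(\cdot,0)\to u_0$ in $L^2(\Omega)$. Uniformly for $t\in[0,T]$, we have $\|\dist(\tilde u^\ve,N^\pm)\|_{L^2(\Omega_t^\pm)}\to0$ and
\[
\Big(\frac\ve2|\nabla\tilde u^\ve|^2+\frac1\ve F(\tilde u^\ve)\Big)\ud x\ \rightharpoonup\ \sigma\,\mathcal H^{m-1}|_{\G_t}.
\]
\item[(b)] If {\rm(R2)} holds and $\alpha_*>\frac12$, then $u_0\in H^1(\Omega_0^\pm)$ and
\[
\limsup_{\ve\to0}H^\ve(0)\le\frac12\int_{\Omega\setminus\G_0}|\nabla u_0|^2\ud x,\qquad\sup_{[0,T]}H^\ve\le C.
\]
\end{itemize}
\end{theorem}

No symmetry is assumed here. A bound on $H^\ve(0)$ is the energy assumption of \cite{LL,Liu,XW1}, so part (b) says that the equation prepares its own data. To identify the bulk dynamics we add the following hypothesis.
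\begin{itemize}
\item[(G)] $F$ is invariant under a closed subgroup $G\subset O(n)$, and each of $N^-$, $N^+$, $\CM$ is a single orbit of $G$.
\end{itemize}
Let $\mathfrak g$ be the Lie algebra of $G$. Derivatives of two-phase maps are always taken in each phase separately. We call $U$ a \emph{regular solution} of \eqref{KRS} if it is a solution that is smooth up to $\G_t$ for $t>0$, attains $u_0$ in the $H^1$ norm of each phase, and satisfies
\begin{equation}\label{regular}
|\nabla U|+t^{1/2}(|\nabla^2U|+|\pa_tU|)+t|\nabla\pa_tU|\le C.
\end{equation}
The weights allow $u_0$ to violate the flux condition, as it does in general.

\begin{theorem}[The full limit system]\label{th3}
Assume the hypotheses of Theorem {\rm\ref{th2}(b)} and {\rm(G)}. Every sequence $\ve\to0$ has a subsequence along which $\tilde u^\ve\to u$ in $C([0,T];L^2(\Omega))$, where $u$ is a weak solution of \eqref{KRS} with $u(\cdot,0)=u_0$. This means that $u\in N^\pm$ in $\Omega_t^\pm$, $\nabla u\in L^\infty_tL^2_x$, $\pa_tu\in L^2_{t,x}$, the traces $(u^-,u^+)$ belong to $\CM$ almost everywhere, and
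\begin{equation}\label{weak}
\int_0^T\!\!\int_\Omega\pa_tu\cdot Au+\nabla u:\nabla(Au)\ud x\ud t=0\quad\text{for all Lipschitz }A:\Omega\times[0,T]\to\mathfrak g.
\end{equation}
If \eqref{KRS} has a regular solution $U$ on $[0,T]$, then $u=U$, the whole family converges, and $\nabla\tilde u^\ve\to\nabla U$ strongly in $L^2$ on compact subsets of $\{d\neq0\}$.
\end{theorem}

By (G), the fields $Au$ are the variations that respect the constraints in \eqref{KRS}. Hence \eqref{weak} is the weak form of the first and last lines of that system. Since $t_\ve\to0$, we also have $u^\ve(\cdot,t)\to u(\cdot,t)$ in $L^2$ for each $t\in(0,T]$.

\begin{theorem}[The three standard models]\label{th4}
Each of the following potentials satisfies {\rm(F1)}, {\rm(F2)}, {\rm(R2)}, {\rm(G)} and $\alpha_*=1$:
\begin{itemize}
\item[(i)] $F(u)=\frac14(|u|^2-a^2)^2(|u|^2-b^2)^2$, where $u\in\BR^n$, $n\ge2$, $0<a<b$;
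\item[(ii)] $F(A)=\frac14|AA^{\mathsf T}-I|^2$, where $A\in\BR^{k\times k}$, $k\ge2$;
\item[(iii)] $F(Q)=\frac12|Q|^2-\sqrt6\operatorname{tr}Q^3+\frac12|Q|^4$ on symmetric traceless $3\times3$ matrices, the normalized Landau-de Gennes potential at the transition temperature.
\end{itemize}
The conclusions of Theorems {\rm\ref{th1}--\ref{th3}} hold for all $g$ in an open dense subset of $C^\infty(\Omega)$, provided that $n\ge3$ in {\rm(i)} and $m\le3$ in {\rm(ii)}. In {\rm(i)} with $n=2$, they hold for admissible $g$, and those of Theorems {\rm\ref{th1}} and {\rm\ref{th2}(a)} hold on an open dense set.
\end{theorem}

In (i), the initial interface is $\{|g|^2=(a^2+b^2)/2\}$, the initial director is $g/|g|$, and \eqref{KRS} is the system of \cite{BS,DW}. In (ii), $\G_0=\{\det g=0\}$ and $u_0$ is the orthogonal polar factor of $g$.

We do not prove (R1) for every potential, and it can fail. If a coordinate axis is invariant and carries a scalar double well, while a cheaper connection leaves the axis, then data on the axis generate a layer with energy larger than $\sigma$. We also do not construct regular solutions. Smooth ones exist for a short time when $u_0$ is smooth in each closed phase and compatible to all orders \cite{XW2}. Singularities of $\G_t$ are not considered.

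There are two main difficulties in the proof. The first is precision. During generation, perturbations are amplified by a factor $\ve^{-1}$. At the end we need the energy up to $o(\ve)$, because the Dirichlet energy of the bulk enters at order $\ve$. As in the scalar theory \cite{dMS,Chen}, the outer approximation is the reaction flow $\Phi_\tau\circ g$, but its error is too large near $\G_0$. We compare this error with the corresponding error for $V_p$, and show that the two cancel to leading order (Lemma \ref{le:match}).

The second difficulty is that the layer must be followed for a time $K|\log\ve|$ in the fast variable, while $V_p$ is not stationary and the wells contribute a continuum of neutral modes. We observe that a curve of almost minimal energy is almost linearly stable (Lemma \ref{le:spec}). This replaces the spectral analysis of \cite{FLWZ,DW}, and it needs no nondegeneracy of the minimal connections.

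After time $t_\ve$ we use the modulated energy of \cite{FLS,LL}. We pass to the limit with the conservation laws of $G$, following Y.~Chen \cite{YChen} for the sphere and X.~Wang \cite{XW1} for model (ii). The uniqueness argument uses an energy inequality in the spirit of Struwe \cite{Str}.

The rest of the paper is arranged as follows. Sections \ref{sec:outer} and \ref{sec:inner} give the outer and inner approximations and prove Theorem \ref{th1}. Section \ref{sec:spec} contains the spectral bound and the error estimate in the layer. Theorems \ref{th2}, \ref{th3} and \ref{th4} are proved in Sections \ref{sec:energy}, \ref{sec:limit} and \ref{sec:models}. The estimates for the reaction flow are proved in the Appendix.

\subsection*{Notations}
\begin{itemize}
\item The fast time is $\tau=t/\ve^2$, and $v(x,\tau)=u^\ve(x,\ve^2\tau)$. Near a point $x_1$ we use $y=(x-x_1)/\ve$, so that $\pa_\tau v=\Delta_yv-f(v)$.
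\item We write $L=|\log\ve|^2$ and $R=\ve^{-\delta}$, where $\delta\in(0,\frac14)$ is small and fixed. Constants are independent of $\ve$ and of the base points, and $\ve$ is small.
\item By the maximum principle, all solutions below stay in a fixed ball. Let $\Lambda_0$ bound $|D^2F|$ there, and let $\Lambda(u)\ge0$ be the negative part of the smallest eigenvalue of $D^2F(u)$. Then $\Lambda$ is Lipschitz, and
\begin{equation}\label{onesided}
-(f(u+r)-f(u))\cdot r\le\min\{\Lambda_0,\Lambda(u)+C|r|\}|r|^2.
\end{equation}
\item With $N=N^-\cup N^+$, on bounded sets we have $F\approx\dist(\cdot,N)^2$ and
\begin{equation}\label{psi}
|\nabla\psi|\le\sqrt{2F},\qquad\psi\le C\dist(\cdot,N^-)^2,\qquad\sigma-\psi\le C\dist(\cdot,N^+)^2.
\end{equation}
In particular, $\CE_I(\gamma)\ge\int_I|(\psi\circ\gamma)'|$.
\end{itemize}

\section{Outer approximation}\label{sec:outer}

\subsection{The reaction flow}
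The manifolds $N^\pm$ and $S$ are normally hyperbolic. We use the following consequences of the stable manifold theorem \cite{Fen}.

The sets $W^\pm$ are open, and $\Phi_\tau\to\Phi_\infty$ exponentially on their compact subsets. There $\int_0^\infty\Lambda(\Phi_\tau)\ud\tau\le C$, so by Gronwall's inequality all derivatives of $\Phi_\tau$ grow at most polynomially in $\tau$. Interpolation then gives
\begin{equation}\label{basin}
\|\Phi_\tau-\Phi_\infty\|_{C^k(\mathcal K)}\le C_{k,\mathcal K}\,e^{-c\tau}\quad\text{for compact }\mathcal K\subset W^\pm.
\end{equation}
It follows that
\begin{equation}\label{beta}
|\beta_p(s)-q^\pm|+|s\beta_p'(s)|+|s^2\beta_p''(s)|\le C|s|^{-c}\quad\text{for }\pm s\ge1.
\end{equation}

The local stable manifold of $S$ is a smooth hypersurface, orthogonal to $\beta_p'(0)$ at $p$. The other points near $S$ leave along the unstable curves, so they lie in $W^\pm$. Hence $W^0$ is an embedded hypersurface. On its compact subsets the limit $p=\Phi_\infty(u)$ is continuous in $u$, and
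\begin{equation}\label{stable}
|\Phi_\tau(u)-p|\le C_\alpha e^{-\alpha\lambda(p)\tau}\quad\text{for every }\alpha<\alpha_*.
\end{equation}

For $x_0\in\G_0$, with $p,\lambda,\nu$ as in Theorem \ref{th1}, we compare two families of trajectories:
\[
\bar v(x,\tau)=\Phi_\tau(g(x)),\qquad\bar w(x,\tau)=\beta_p\big(c_*(x_0)e^{\lambda\tau}\nu\cdot(x-x_0)\big).
\]

\begin{lemma}\label{le:ode}
There exist $d_0,c_0>0$ and a positive continuous function $c_*$ on $\G_0$ with the following property. Let $x_1=x_0+d\nu$ with $|d|\le d_0$, and set $\ell(\tau)=|d|+e^{-\lambda\tau}$. For $0\le s\le\tau$, $|x-x_1|\le c_0\ell(\tau)$, $k\ge0$ and $\alpha<\alpha_*$,
\begin{gather}
|\nabla^k\bar v(x,\tau)|\le C\ell(\tau)^{-k},\qquad\exp\int_s^\tau\Lambda(\bar v(x_1,s'))\ud s'\le C\,\frac{\ell(s)}{\ell(\tau)},\label{ode1}\\
|\nabla^k(\bar v-u_0)(x,\tau)|\le C|d|^{-k}(|d|e^{\lambda\tau})^{-c}\quad\text{if }|d|e^{\lambda\tau}\ge1,\label{ode2}\\
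|\nabla^k(\bar v-\bar w)(x,\tau)|\le C\ell(\tau)^{\alpha-k}.\label{ode3}
\end{gather}
The bounds \eqref{ode1}, \eqref{ode2} also hold for $\bar w$, with $q^\pm$ in place of $u_0$. At points $x_1$ at distance at least $d_0$ from $\G_0$ (for $\bar w$, from the tangent plane at $x_0$), \eqref{ode1} holds with $\ell=1$, and \eqref{ode2} holds with right-hand side $Ce^{-c\tau}$.
\end{lemma}

The proof is given in Appendix \ref{app}.

\subsection{Error of the outer approximation}
Over times of order $|\log\ve|$, the solution is insensitive to what happens at distance $L$ in the variable $y$. The next lemma makes this precise.

\begin{lemma}\label{le:local}
Let $L/8\le L'\le L$ and $\tau_2\le K|\log\ve|$. Let $r$ be smooth with $|r|\le C$ on $\{|y|\le L'\}\times[0,\tau_2]$, and suppose that $|r(\cdot,0)|\le b_0$ and
\[
r\cdot(\pa_\tau r-\Delta_yr)\le\min\{\Lambda_0,a(\tau)+C|r|\}|r|^2+j(\tau)|r|,\qquad a,j\ge0.
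\]
Let $b$ solve $b'=ab+j$, $b(0)=b_0$, and assume $b\le\ve^\delta$ on $[0,\tau_2]$. Then $|r|\le e^Kb+\ve^{10}$ for $|y|\le L'/2$.
\end{lemma}

\begin{proof}
Let $\tilde b\le e^Kb$ solve the same ODE with $\tilde a=a+1/|\log\ve|$ in place of $a$. Put
\[
\Theta=C_1\exp\big((2\Lambda_0+m+2)\tau+\sqrt{1+|y|^2}-L'\big).
\]
For large $C_1$ we have $|r|<\tilde b+\Theta$ on the parabolic boundary. Moreover,
\[
(\pa_\tau-\Delta_y)(\tilde b+\Theta)>\tilde a\tilde b+j+2\Lambda_0\Theta.
\]
Suppose that $|r|$ reaches $\tilde b+\Theta$ for the first time at an interior point. There $(\pa_\tau-\Delta_y)|r|$ is at least the left-hand side above. If $\Theta\ge\tilde b$ at this point, then $(\pa_\tau-\Delta_y)|r|\le2\Lambda_0\Theta+j$. If $\Theta\le\tilde b$, then $C|r|\le1/|\log\ve|$, so $(\pa_\tau-\Delta_y)|r|\le\tilde a\tilde b+\Lambda_0\Theta+j$. Both cases are contradictory. Finally, $\Theta\le\ve^{10}$ for $|y|\le L'/2$.
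\end{proof}

Write $\rho(\tau)=\ell(\tau)/\ve\le C/\ve$. This is the nonincreasing length scale of $\bar v$ in the variable $y$.

\begin{proposition}\label{pr:outer}
If $x_1\in\Omega$, $\tau\le K|\log\ve|$ and $\rho(\tau)\ge R$, then
\[
|v-\bar v|\le CL\rho(\tau)^{-2}\quad\text{for }|y|\le L/2.
\]
\end{proposition}

\begin{proof}
The error $r=v-\bar v$ vanishes initially and solves
\[
\pa_\tau r-\Delta_yr=-\big(f(\bar v+r)-f(\bar v)\big)+\Delta_y\bar v.
\]
By \eqref{onesided} and \eqref{ode1}, Lemma \ref{le:local} applies on $|y|\le L$ with
\[
a=\Lambda(\bar v(x_1,\cdot))+CL/R,\qquad j=C\rho^{-2}.
\]
Since $\exp\int_s^\tau a\le C\rho(s)/\rho(\tau)$, we get $b(\tau)\le C\rho(\tau)^{-1}\int_0^\tau\rho^{-1}\le CL\rho(\tau)^{-2}$.
\end{proof}

\section{Inner approximation}\label{sec:inner}

\subsection{The generating profile}
Put $\bar V(z,\tau)=\beta_p(ze^{\lambda\tau})$.

\begin{lemma}\label{le:profile}
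Problem \eqref{profile} has a unique bounded solution $V_p$. For each $\tau_0$ there is a constant $C$, independent of $p$, such that
\begin{equation}\label{Vbound}
|V_p-\bar V|\le Ce^{2\lambda\tau}(1+z^2e^{2\lambda\tau})^{-1/2}\quad\text{for }\tau\le\tau_0.
\end{equation}
If a closed convex set contains $\beta_p(\BR)$ and is positively invariant under $\Phi_\tau$, then $V_p$ takes values in it.
\end{lemma}

\begin{proof}
Let $\omega=(1+z^2e^{2\lambda\tau})^{-1}$, so that $\pa_\tau\omega=-2\lambda\omega(1-\omega)$. We have $\Lambda(\beta_p(0))=\lambda$ and $\Lambda(\beta_p(\pm\infty))=0$. Hence, for a large constant $M$,
\[
\Lambda(\bar V)\le\lambda\omega+\lambda/4+2\lambda M\omega(1-\omega).
\]
Therefore both $\Theta_1=e^{2\lambda\tau}\omega^{1/2}e^{-M\omega}$ and $\Theta_2=e^{3\lambda\tau/2}e^{-M\omega}$ satisfy
\[
\pa_\tau\Theta_i\ge(\Lambda(\bar V)+\lambda/4)\Theta_i,\qquad|\pa_z^2\Theta_i|\le Ce^{2\lambda\tau}\Theta_i.
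\]
Also $|\pa_z^2\bar V|\le C\Theta_1$ by \eqref{beta}.

Let $V^j$ solve the equation with $V^j=\bar V$ at time $-j$. The difference $r=V^j-\bar V$ satisfies, in the sense of distributions,
\[
\pa_\tau|r|\le\pa_z^2|r|+(\Lambda(\bar V)+C|r|)|r|+|\pa_z^2\bar V|.
\]
A large multiple of $\Theta_1$ is a supersolution for $\tau\le-\tau_1$, where $\tau_1$ is large and independent of $j$. A subsequence of $V^j$ thus converges to a solution satisfying \eqref{Vbound} for $\tau\le-\tau_1$. On $[-\tau_1,\tau_0]$ we use the supersolution $Ce^{C\tau}(1+z^2)^{-1/2}$.

The difference of two solutions of \eqref{profile} is $o(\Theta_2)$ as $\tau\to-\infty$, uniformly in $z$. By comparison, it is bounded by every positive multiple of $\Theta_2$ for very negative $\tau$, so it vanishes. The last assertion holds for each $V^j$ by the invariance principle for convex sets \cite{Wei}, and it passes to the limit.
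\end{proof}

By \eqref{beta} and \eqref{Vbound}, $V_p(z,\tau)\to q^\pm$ as $z\to\pm\infty$, uniformly in $p$ for each fixed $\tau$.

We also record a property of minimal connections. Along such a curve, $|\gamma'|^2=2F(\gamma)$ and $\CE_{[z,\infty)}(\gamma)=\sigma-\psi(\gamma(z))$. By \eqref{psi}, this tail energy is at most $CF(\gamma(z))$ once $\gamma$ is near $N^+$, so it decays exponentially. The same holds at $-\infty$. In particular the ends of $\gamma$ exist, and (R2) gives
\begin{equation}\label{gamma}
|\gamma_p(z)-q^\pm|+|\gamma_p'(z)|\le Ce^{-c|z|}\quad\text{for }\pm z\ge0,\text{ uniformly in }p.
\end{equation}
By parabolic regularity, the bound in (R2) also holds for the $z$-derivative. Hence (R2) implies (R1) for small $\kappa$.

\subsection{Matching}
The inner approximation at $x_0\in\G_0$ is the exact planar solution
\[
w(x,\tau)=V_p\big(\nu\cdot(x-x_0)/\ve,\ \tau-\tau_\ve\big).
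\]
By the choice of $\tau_\ve$, the same substitution turns $\bar V$ into $\bar w$. Thus \eqref{Vbound} gives $|w-\bar w|\le C\ve^2$ at $\tau=0$.

\begin{lemma}\label{le:match}
Let $x_1=x_0+d\nu$, $\tau\le K|\log\ve|$ and $\rho(\tau)\ge R$. Then
\begin{equation}\label{match0}
|w-\bar w|\le CL\rho^{-2}\quad\text{for }|y|\le L/2.
\end{equation}
If also $|d|\le d_0$ and $\alpha<\alpha_*$, then for $|y|\le L/4$,
\begin{equation}\label{match}
|(v-\bar v)-(w-\bar w)|\le CL^2\ell^\alpha\rho^{-2},\qquad|v-w|\le C\ell^\alpha.
\end{equation}
\end{lemma}

\begin{proof}
The proof of Proposition \ref{pr:outer} gives \eqref{match0}. The initial error adds only $C\ve^2\rho(0)/\rho\le C\rho^{-2}$.

Put $r=v-\bar v$ and $\tilde r=w-\bar w$. Then
\begin{align*}
(\pa_\tau-\Delta_y)(r-\tilde r)=&-\big(f(\bar v+r)-f(\bar v+\tilde r)\big)+\Delta_y(\bar v-\bar w)\\
&-\big(f(\bar v+\tilde r)-f(\bar v)-f(\bar w+\tilde r)+f(\bar w)\big).
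\end{align*}
The last bracket is at most $C|\tilde r||\bar v-\bar w|$. By \eqref{ode3}, \eqref{match0} and Proposition \ref{pr:outer}, Lemma \ref{le:local} applies on $|y|\le L/2$ with the same $a$ as before, and with
\[
b_0=C\ve^2,\qquad j=CL\ell^\alpha\rho^{-2}.
\]
The product $\rho j=CL\ve^\alpha\rho^{\alpha-1}$ is nondecreasing in time, since $\alpha<1$. Therefore
\[
b(\tau)\le C\rho^{-1}\big(\ve+\tau L\ve^\alpha\rho^{\alpha-1}\big)\le CL^2\ell^\alpha\rho^{-2}.
\]
This is the first bound in \eqref{match}. The second follows from \eqref{ode3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
For $|z|\ge R$ the result follows from \eqref{match}. Let $|z|\le R$, take $x_1=x_0+\ve z\nu$, and fix $\alpha'\in(\alpha,\alpha_*)$. Define $\tau_*$ by $e^{-\lambda\tau_*}=\ve R$. Then $R\le\rho(\tau_*)\le2R$, so
\begin{equation}\label{start}
|v-w|(\cdot,\tau_*)\le C(\ve R)^{\alpha'}\quad\text{for }|y|\le L/4.
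\end{equation}
Moreover, $\tau_\ve-\tau_*=\lambda^{-1}\delta|\log\ve|+O(1)$. We apply Lemma \ref{le:local} to $v-w$ from time $\tau_*$, with $a=\Lambda_0$ and $j=0$. It gives $|v-w|\le C\ve^{\alpha'-C_0\delta}$ at $x_1$ up to time $\tau_\ve+\tau_0$, where $C_0$ is independent of $\delta$. Choose $\delta$ so that $\alpha'-C_0\delta\ge\max\{\alpha,2\delta\}$.
\end{proof}

\section{Spectral lower bound and error estimate in the layer}\label{sec:spec}

Throughout this section we assume (R1). Put $\tau^*=\tau_\ve+2\kappa^{-1}\delta|\log\ve|$.

\begin{lemma}[Spectral lower bound]\label{le:spec}
Let $\tau^*\le\tau\le K|\log\ve|$ and $V=V_p(\cdot,\tau-\tau_\ve)$. Then
\[
\mathcal Q(\varphi):=\int_\BR|\varphi'|^2+D^2F(V)\varphi\cdot\varphi\ud z\ge-o(1)\int_\BR|\varphi|^2\ud z\quad\text{for all }\varphi\in H^1(\BR;\BR^n),
\]
where $o(1)\to0$ as $\ve\to0$, uniformly in $x_0$ and $\tau$.
\end{lemma}

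\begin{proof}
By \eqref{match0} and \eqref{beta}, $V=q^\pm+o(1)$ for $\pm z\ge R$. Let $I=[-2R,2R]$. Since $2R\le e^{\kappa(\tau-\tau_\ve)}$, condition (R1) gives $\CE_I(V)\le\sigma+o(1)$.

First let $\varphi\in H_0^1(I)$ with $\|\varphi\|_{H^1}=1$, and let $0<s<1$. Then
\[
\CE_I(V\pm s\varphi)\ge\psi(V(2R))-\psi(V(-2R))\ge\sigma-o(1).
\]
Adding these two inequalities cancels the first variation:
\[
2\sigma-o(1)\le2\CE_I(V)+s^2\mathcal Q(\varphi)+Cs^3.
\]
Letting $s$ tend to zero slowly, we obtain $\mathcal Q(\varphi)\ge-o(1)\|\varphi\|_{H^1}^2$. Since $\|\varphi'\|_2^2\le\mathcal Q(\varphi)+\Lambda_0\|\varphi\|_2^2$, the claim follows for $\varphi\in H_0^1(I)$.

If $\varphi$ vanishes on $[-R,R]$, the claim holds because $D^2F(V)\ge-o(1)$ on its support. In general, take $\chi_1^2+\chi_2^2=1$ with $\chi_1=1$ on $[-R,R]$, $\chi_1=0$ outside $I$, and $|\chi_i'|\le C/R$. Then
\[
\mathcal Q(\varphi)\ge\mathcal Q(\chi_1\varphi)+\mathcal Q(\chi_2\varphi)-CR^{-2}\|\varphi\|_2^2.\qedhere
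\]
\end{proof}

\begin{proposition}\label{pr:core}
Let $0<\alpha<\alpha_*$. If $\delta$ is small enough and $K$ is large, then
\[
|v-w|+|\nabla_y(v-w)|\le\ve^\alpha\quad\text{at }x_1=x_0+\ve z\nu,\quad|z|\le R,\quad\tau=K|\log\ve|.
\]
\end{proposition}

\begin{proof}
Let $\chi(y)\in[0,1]$ be a smooth function equal to $1$ for $|y|\le L/8$ and to $0$ for $|y|\ge L/4$. Let $\hat v$ solve the equation on $\BR^m$ with datum $w+\chi(v-w)$ at time $\tau_*$. Lemma \ref{le:local} with $b=0$ gives $|v-\hat v|\le\ve^{10}$ for $|y|\le L/16$.

Put $\phi=\hat v-w$, and take norms in $y\in\BR^m$. By \eqref{start}, $\|\phi(\tau_*)\|_2+\|\phi(\tau_*)\|_\infty\le\ve^{\alpha'-2\delta}$, where $\alpha<\alpha'<\alpha_*$. The function $\phi$ solves a linear parabolic system with coefficients bounded by $\Lambda_0$, and $\tau^*-\tau_*\le C\delta|\log\ve|$. Hence
\[
\|\phi(\tau)\|_2\le\ve^{\alpha'-C_0\delta}\ \text{ on }[\tau_*,\tau^*],\qquad\|\phi(\tau)\|_\infty\le C\|\phi(\tau-1)\|_2\ \text{ for }\tau\ge\tau_*+1,
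\]
where $C_0$ is independent of $\delta$ and $K$.

For $\tau\ge\tau^*$, we apply Lemma \ref{le:spec} on each line parallel to $\nu$. This yields
\[
\frac{\mathrm d}{\mathrm d\tau}\|\phi\|_2^2\le\big(o(1)+C\|\phi\|_\infty\big)\|\phi\|_2^2.
\]
Choose $\delta$ with $\alpha'-(C_0+1)\delta>\alpha$. A continuation argument shows that up to time $K|\log\ve|$ the norm $\|\phi\|_2$ grows by at most a factor $\ve^{-o(1)}$. Thus $|v-w|\le C\ve^{\alpha'-(C_0+1)\delta}$ for $|y|\le1$ on the last unit time interval. The interior gradient estimate completes the proof.
\end{proof}

\section{Uniform energy estimate}\label{sec:energy}

Decrease $d_0$ so that $d$ is smooth on $\{|d|\le2d_0\}$ for $0\le t\le T$. Let $\eta$ be smooth, even, nonincreasing on $[0,\infty)$ and supported in $(-d_0,d_0)$, with $\eta(0)=1$ and $\eta''(0)<0$. Then $1-|\xi|^2\ge c\,d^2$. Let $\vartheta$ be smooth, odd and nondecreasing, with $\vartheta(s)=s$ near $0$ and $\vartheta$ constant on $[d_0,\infty)$. We measure the error in the position of the phases by
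\[
\mathcal B^\ve(t)=\int_\Omega\vartheta(d)\big(\sigma\mathbf 1_{\Omega_t^+}-\psi(\tilde u^\ve)\big)\ud x.
\]
The integrand is nonnegative.

\subsection{The energy at the end of generation}

\begin{proposition}\label{pr:init}
Under {\rm(R1)}, we have $\ve H^\ve(0)\to0$, $\mathcal B^\ve(0)\to0$ and $\tilde u^\ve(\cdot,0)\to u_0$ in $L^2$. Under {\rm(R2)} and $\alpha_*>\frac12$, we have $u_0\in H^1(\Omega_0^\pm)$ and
\[
\limsup_{\ve\to0}H^\ve(0)\le\frac12\int_{\Omega\setminus\G_0}|\nabla u_0|^2\ud x.
\]
\end{proposition}

\begin{proof}
We refer to the two cases as (a) and (b). Fix $\alpha\in(0,\alpha_*)$, with $\alpha>\frac12$ in case (b). Take $\delta<\alpha$ as in Proposition \ref{pr:core}, with $\delta<2\alpha-1$ in case (b). We choose $K$ so large that the right-hand side of \eqref{ode2} is $O(\ve^{10})$ for $|d|\ge\ve$, $k\le2$ and $\tau\ge K|\log\ve|-1$. In case (b) we also require $|V_p(\cdot,\tau-\tau_\ve)-\gamma_p|=O(\ve^{10})$ for these $\tau$.

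\emph{The bulk $\{|d|\ge\ve R\}$.} Put $\alpha_0=0$ in case (a) and $\alpha_0=\alpha$ in case (b). Letting $\tau\to\infty$ in Lemma \ref{le:ode} gives
\[
|\nabla^ku_0|\le C|d|^{\alpha_0-k},\qquad k=1,2.
\]
In case (b) this implies $u_0\in H^1(\Omega_0^\pm)$. We claim that
\begin{equation}\label{bulk}
|v-u_0|+\ve|\nabla(v-u_0)|\le b:=CL^2\ve^2|d|^{\alpha_0-2}\quad\text{at }\tau=K|\log\ve|.
\end{equation}
The bound for $|v-u_0|$ holds on the last unit time interval, for $|y|\le1$. In case (a), or if $|d|\ge d_0$, it follows from Proposition \ref{pr:outer}. In the remaining case it follows from \eqref{match}, since $w-\bar w=O(\ve^{10})$ there by (R2) and \eqref{gamma}. The gradient bound is then the interior estimate for
\[
(\pa_\tau-\Delta_y)(v-u_0)=-(f(v)-f(u_0))+\ve^2\Delta u_0.
\]

Since $F(v)\le Cb^2$, \eqref{psi} and \eqref{bulk} give $h^\ve\le\frac12(|\nabla u_0|+Cb/\ve)^2$. We have
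\[
\int_{|d|\ge\ve R}\frac{b^2}{\ve^2}\ud x\le CL^4\ve^{2\alpha_0-1}R^{2\alpha_0-3}.
\]
This is $o(\ve^{-1})$ in case (a) and $o(1)$ in case (b). In case (a) we also have $\int_{|d|\ge\ve R}|\nabla u_0|^2\le C/(\ve R)$. So the bulk contributes $o(\ve^{-1})$ to $H^\ve(0)$ in case (a), and at most $\frac12\int|\nabla u_0|^2+o(1)$ in case (b). The statements on $\mathcal B^\ve(0)$ and on $L^2$ convergence also follow from \eqref{bulk}, because the layer has vanishing volume.

\emph{The layer $\{|d|\le\ve R\}$.} Consider the normal segment $x_0+\ve z\nu$, $z\in I=[-R,R]$. The derivatives of $w$ orthogonal to $\nu$ vanish, and $1-\eta(\ve z)\le C\ve^2R^2$. By Proposition \ref{pr:core},
\begin{equation}\label{line}
\int_I\ve^2h^\ve\ud z\le\CE_I(v)-\big[\psi(v)\big]_{-R}^R+CR\ve^{2\alpha}+C\ve^2R^3.
\end{equation}
Since $h^\ve\ge0$, the layer contributes to $H^\ve(0)$ at most $C/\ve$ times the supremum of \eqref{line} over $x_0$.

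In case (a), $\CE_I(v)\le\CE_I(w)+CR\ve^\alpha\le\sigma+o(1)$, while $[\psi(v)]_{-R}^R\ge\sigma-o(1)$. So \eqref{line} is $o(1)$.

In case (b), write $v=\gamma_p+\phi$ with $|\phi|+|\phi'|\le C\ve^\alpha$. Since $\gamma_p''=f(\gamma_p)$, \eqref{gamma} and \eqref{psi} give
\[
\CE_I(v)\le\sigma+\big[\gamma_p'\cdot\phi\big]_{-R}^R+CR\ve^{2\alpha}\le\sigma+CR\ve^{2\alpha},\qquad\big[\psi(v)\big]_{-R}^R\ge\sigma-C\ve^{2\alpha}.
\]
So \eqref{line} is $o(\ve)$.
\end{proof}

\subsection{Propagation}
We give the computation of \cite{FLS,LL} as an identity, which will be needed again in Section \ref{sec:limit}. In this subsection we write $u$ for $\tilde u^\ve$, and we sum over repeated indices.

Let $B$ be a smooth vector field equal to $-\pa_td\,\nabla d$ on $\{|d|\le d_0\}$. A dot denotes $\pa_t+B\cdot\nabla$. Then $\dot d=0$ on $\{|d|\le d_0\}$, and hence
\begin{equation}\label{xi}
\dot\xi_i=-\pa_iB_j\,\xi_j,\qquad\xi_i\xi_j\pa_iB_j=0.
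\end{equation}
Set $\theta=B\cdot\xi+\dv\xi=\eta(d)(\Delta d-\pa_td)+\eta'(d)$. Mean curvature flow gives $\Delta d=\pa_td$ on $\G_t$, so $\theta^2\le C(1-|\xi|^2)$.

Let $\psi_k$ be radial mollifications of $\psi$, and let $Z$ be a weak-$*$ limit of $\ve^{-1}\nabla\psi_k(u)$ as $k\to\infty$. Then, almost everywhere,
\[
\pa\psi(u)=\ve Z\cdot\pa u\ \text{ for }\pa=\pa_t,\pa_j,\qquad\ve^2|Z|^2\le2F(u).
\]
Define $Y_j=\pa_ju-\xi_jZ$ and $P=\ve^{-2}F(u)-\frac12|\xi|^2|Z|^2$. We have
\begin{equation}\label{coerc}
h^\ve=\tfrac12|Y|^2+P,\qquad P\ge(1-|\xi|^2)\ve^{-2}F(u)\ge\tfrac12(1-|\xi|^2)|Z|^2.
\end{equation}

Let $e=\frac12|\nabla u|^2+\ve^{-2}F(u)$. Multiplying \eqref{AC} by $\dot u$ and integrating by parts gives
\[
\frac{\mathrm d}{\mathrm dt}\int e=\int-\pa_tu\cdot\dot u+e\dv B-\pa_iB_j\,\pa_iu\cdot\pa_ju.
\]
For any Lipschitz function $\Psi$, approximation by smooth functions gives
\[
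\frac{\mathrm d}{\mathrm dt}\int\xi\cdot\nabla\Psi=\int\dot\xi\cdot\nabla\Psi-\dot\Psi\dv\xi-\xi_i\pa_iB_j\pa_j\Psi+(\xi\cdot\nabla\Psi)\dv B.
\]
We take $\Psi=\psi(u)/\ve$, subtract, and use \eqref{xi}. The result is
\begin{equation}\label{identity}
\frac{\mathrm dH^\ve}{\mathrm dt}=\int_\Omega-|\dot u|^2+\dot u\cdot(B_jY_j+\theta Z)+h^\ve\dv B-\pa_iB_j\,Y_i\cdot Y_j\ud x.
\end{equation}
By \eqref{coerc}, Young's inequality and Gronwall's inequality,
\begin{equation}\label{gronwall}
\sup_{[0,T]}H^\ve+\int_0^T\!\!\int_\Omega|\dot u|^2\le CH^\ve(0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th2}]
Part (b) follows from Proposition \ref{pr:init} and \eqref{gronwall}.

For (a), these give $\sup_t\ve H^\ve\to0$. Since $B$ transports both $\vartheta(d)$ and $\Omega_t^+$,
\[
\frac{\mathrm d\mathcal B^\ve}{\mathrm dt}\le C\mathcal B^\ve+\ve\int|\vartheta(d)Z||\dot u|\le C\mathcal B^\ve+C\ve H^\ve+\ve\int|\dot u|^2.
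\]
Hence $\sup_t\mathcal B^\ve\to0$, and $\psi(u)\to\sigma\mathbf 1_{\Omega_t^+}$ in $L^1$, uniformly in $t$. For smooth $\varphi$ we obtain
\[
\int\varphi\,\ve e=\int\varphi\,\ve h^\ve-\int\psi(u)\dv(\varphi\xi)\ \to\ \sigma\int_{\G_t}\varphi\ud\mathcal H^{m-1}.
\]
In particular, $\int F(u)\le C\ve$. We conclude with the pointwise bounds
\[
\dist(u,N^-)^2\le C(F(u)+\psi(u)),\qquad\dist(u,N^+)^2\le C(F(u)+\sigma-\psi(u)).\qedhere
\]
\end{proof}

\section{The limit system}\label{sec:limit}

This section proves Theorem \ref{th3}. We keep the notation $Y,Z,P$ for the fields associated with $\tilde u^\ve$.

\subsection{Compactness and the weak formulation}
By \eqref{coerc} and \eqref{gronwall}, $\tilde u^\ve(\cdot,t)$ is bounded in $H^1_{\rm loc}(\Omega\setminus\G_t)$, and its material derivative is bounded in $L^2_{t,x}$. Together with the $L^\infty$ bound, this gives a subsequence converging in $C([0,T];L^2)$. The limit $u$ satisfies $u(\cdot,0)=u_0$ and $u\in N^\pm$ in $\Omega_t^\pm$, and the material derivatives converge weakly to $\dot u$.

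The functions $\psi_k$ are $G$-invariant, so $Z\cdot X\tilde u^\ve=0$ for all $X\in\mathfrak g$. Since $T_qN^\pm=\mathfrak gq$, every local weak limit of $Z$ is normal to $N^\pm$ at $u$. The field $Y$ is bounded in $L^\infty_tL^2_x$, and therefore
\begin{equation}\label{Ylimit}
Y-\nabla u\ \text{ and }\ \theta Z\ \text{ converge weakly in $L^2_{t,x}$ to fields normal to $N^\pm$ at $u$.}
\end{equation}
Here $\nabla u$ is the tangential part of the weak limit of $Y$, so it lies in $L^\infty_tL^2_x$. Hence $\pa_tu=\dot u-B\cdot\nabla u\in L^2_{t,x}$.

We multiply \eqref{AC} by $A\tilde u^\ve$. The potential term vanishes by invariance, and $A$ is skew-symmetric. Thus
\[
\int_0^T\!\!\int_\Omega\big((\pa_t+B\cdot\nabla)\tilde u^\ve-B_jY_j\big)\cdot A\tilde u^\ve+Y_j\cdot(\pa_jA)\tilde u^\ve=0.
\]
Passing to the limit gives \eqref{weak}.

\subsection{The minimal pair condition}
Fix a typical time $t$. By Fatou's lemma, for almost every $x\in\G_t$ there is a further subsequence such that, on the segment $x+r\nu$, $|r|<d_0$,
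\[
\int h^\ve\ud r\le M<\infty,\qquad\tilde u^\ve\to u\ \text{ locally uniformly for }r\ne0.
\]
Choose $r_\ve\to0$ at which $\psi(\tilde u^\ve)=\sigma/2$, and put $\gamma^\ve(z)=\tilde u^\ve(x+(r_\ve+\ve z)\nu)$. Since $0\le\psi\le\sigma$, we have $\int\eta\,\pa_r\psi=-\int\eta'\psi\le\sigma$. Hence the total energy of $\gamma^\ve$ is at most $\sigma+M\ve$.

A subsequence converges locally uniformly to a curve $\gamma$ with $\CE_\BR(\gamma)\le\sigma$. The function $\psi\circ\gamma^\ve$ has total variation at most $\sigma+o(1)$, and it increases from $o(1)$ to $\sigma-o(1)$. So $\psi\circ\gamma$ is nondecreasing, with value $\sigma/2$ at $0$. Having finite energy, $\gamma$ approaches $N$ at both ends. It therefore goes from $N^-$ to $N^+$, and it is a minimal connection.

It follows that the energy of $\gamma^\ve$ on $\{|z|\ge z_0\}$ tends to zero as $\ve\to0$ and then $z_0\to\infty$. On this set $\gamma^\ve$ stays close to $N^\pm$. If $\pi$ is the nearest point projection onto $N$ and $X$ ranges over a basis of $\mathfrak g$, then
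\[
|(\pi\gamma^\ve)'|\le C\sum_X|(\gamma^\ve)'\cdot X\gamma^\ve|+C\dist(\gamma^\ve,N)|(\gamma^\ve)'|.
\]
The integral of the last term is bounded by the tail energy. The sum is at most $C\ve|Y|$, so its integral up to distance $r$ from $x$ is at most $C\sqrt{Mr}+o(1)$. We conclude that
\[
|u(x\pm r\nu)-\gamma(\pm\infty)|\le C\sqrt{Mr}.
\]
Letting $r\to0$ shows that $(u^-,u^+)(x)\in\CM$.

\subsection{An energy inequality}
Write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\Omega)$, and set
\[
\mathfrak b(\phi,\phi')=\int_\Omega(\dv B)\nabla\phi:\nabla\phi'-(\pa_iB_j+\pa_jB_i)\pa_i\phi\cdot\pa_j\phi'.
\]
Along a subsequence, $\int_\Omega\frac12|Y-\nabla u|^2+P$ converges weakly-$*$ in $L^\infty(0,T)$ to some $\CD\ge0$. We claim that for almost every $t$,
\begin{equation}\label{EI}
\tfrac12\|\nabla u(t)\|^2+\CD(t)\le\tfrac12\|\nabla u_0\|^2+\int_0^t-(\pa_tu,\dot u)+\tfrac12\mathfrak b(u,u)+C\CD\ud s.
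\end{equation}
To see this, integrate \eqref{identity} in time and use Proposition \ref{pr:init}. Write the material derivative of $\tilde u^\ve$ as $\dot u+a_1$, and write $B_jY_j+\theta Z=B\cdot\nabla u+a_2$ and $Y=\nabla u+a_3$. The terms linear in the $a_i$ vanish in the limit, by \eqref{Ylimit} and because $\dot u$ and $\nabla u$ are tangential. The remaining error terms are at most
\[
-|a_1|^2+a_1\cdot a_2+C(|a_3|^2+P)\le C(|a_3|^2+P).
\]
Averaging in $t$ and letting $\ve\to0$ proves \eqref{EI}.

\subsection{Identification with a regular solution}
Let $U$ be a regular solution, and now let $w=u-U$. Define
\[
\CR_\phi(\phi')=(\pa_t\phi,\phi')+(\nabla\phi,\nabla\phi').
\]
Integration by parts gives
\[
\CR_U(\phi)=\int_\Omega\bn\cdot\phi+\int_{\G_t}\bn_\G\cdot(\phi^-,\phi^+)=:\langle\bn,\phi\rangle,
\]
where $\bn=\pa_tU-\Delta U$ is normal to $N^\pm$ and $\bn_\G=(\pa_\nu U^-,-\pa_\nu U^+)$ is normal to $\CM$. The field $\bn$ is given by the second fundamental form applied to $\nabla U$. So by \eqref{regular} both fields are bounded, and their material derivatives are $O(t^{-1})$.

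There is a $\mathfrak g$-valued field $A$, continuous across $\G_t$, such that
\[
\dot U=AU,\qquad|A|\le Ct^{-1/2},\qquad|\nabla A|\le Ct^{-1}.
\]
Indeed, on $\G_t$ we have $(\dot U^-,\dot U^+)\in T\CM$, and we take the solution $A_\G$ of least norm. We extend it along the normals with a cut-off. In each phase we then add the least norm solution $A'$ of $A'U=\dot U-A_\G U$, which vanishes on $\G_t$.

Let $\langle\bn',\cdot\rangle$ denote the pairing with $\dot\bn+\bn\dv B$ and $\dot\bn_\G+\bn_\G\dv_\G B$. For $t>0$,
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\tfrac12\|\nabla U\|^2&=-(\pa_tU,\dot U)+\tfrac12\mathfrak b(U,U),\\
\frac{\mathrm d}{\mathrm dt}\big[(\nabla U,\nabla w)-\langle\bn,w\rangle\big]&=(\nabla\dot U,\nabla w)+\mathfrak b(U,w)-(\pa_tU,\dot w)-\langle\bn',w\rangle.
\end{align*}
The second identity follows from $\CR_U(\dot w)=\langle\bn,\dot w\rangle$ if $w$ is smooth in each phase, and it extends by density. The bracket tends to zero as $t\to0$, because $w(t)\rightharpoonup0$ in $H^1$ of each phase. Subtracting both identities from \eqref{EI}, we get
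\begin{equation}\label{rel}
\tfrac12\|\nabla w\|^2+\langle\bn,w\rangle+\CD\le\int_0^t-(\pa_tw,\dot w)+\tfrac12\mathfrak b(w,w)+\langle\bn',w\rangle-\CR_w(\dot U)+C\CD\ud s.
\end{equation}
Since $\CR_u(Au)=\CR_U(AU)=0$, we have $-\CR_w(\dot U)=\CR_u(Aw)$. Therefore
\begin{equation}\label{rel2}
\langle\bn',w\rangle-\CR_w(\dot U)=\langle\bn'-A\bn,w\rangle+(\pa_tw,Aw)+(\pa_jw,(\pa_jA)w).
\end{equation}

Differentiating $\bn\cdot XU=0$ and using $[X,A]\in\mathfrak g$ gives $(\dot\bn-A\bn)\cdot XU=0$ for all $X\in\mathfrak g$. The same holds for $\bn_\G$. Thus $\bn'-A\bn$ is again normal. The normal component of a chord of a compact submanifold is quadratic in its length. By the minimal pair condition and the trace inequality,
\[
|\langle\bn,w\rangle|+t|\langle\bn'-A\bn,w\rangle|\le C\|w\|\,(\|w\|+\|\nabla w\|).
\]

Put $\mathcal I(t)=\int_0^t\|\dot w\|^2$ and $\mathcal G=\|\nabla w\|^2+\CD+\mathcal I$. Since $w(0)=0$, we have $\|w\|^2\le Ct\,\mathcal I$. So \eqref{rel2} is at most $\frac14\|\dot w\|^2+Ct^{-1/2}\mathcal G$, while $-(\pa_tw,\dot w)\le-\frac34\|\dot w\|^2+C\mathcal G$. For any $\delta_1>0$ we also have
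\[
\|w\|^2\le C\int_0^t\|w\|\|\dot w\|\ud s\le\delta_1\mathcal I+C_{\delta_1}\int_0^t\mathcal G\ud s.
\]
This allows us to absorb $\langle\bn,w\rangle$ in \eqref{rel}, and we obtain
\[
\mathcal G(t)\le C\int_0^ts^{-1/2}\mathcal G(s)\ud s.
\]
Hence $u=U$ and $\CD=0$. By \eqref{coerc}, $\CD=0$ gives the strong convergence of the gradients away from the interface. Theorem \ref{th3} is proved.\qed

\section{Relaxation of the generating profile}\label{sec:models}

\subsection{A static criterion}
Solutions of gradient systems on the line may relax to chains of several fronts \cite{BOS,Ris}. We exclude such chains by a gluing argument. For a scalar equation the resulting convergence is due to Fife-McLeod \cite{FM}.

\begin{proposition}\label{pr:static}
Assume {\rm(F1)}, {\rm(F2)}. Let $S$ be a finite union of orbits of a group of linear isometries preserving $F$, $N^-$ and $N^+$; the trivial group is allowed. Suppose that for each $p\in S$ there is a closed convex set $\mathcal C$, with affine hull $\Pi$, such that:
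\begin{itemize}
\item[(C1)] $\mathcal C$ contains $\beta_p(\BR)$ and is positively invariant under $\Phi_\tau$. It meets $N$ only at $q^\pm(p)$, and these are nondegenerate minima of $F|_\Pi$.
\item[(C2)] Up to translation and reflection of $z$, the equation $\gamma''=f(\gamma)$ has exactly one nonconstant solution $\gamma$ of finite energy with values in $\mathcal C$. It is a minimal connection, and its second variation within $\Pi$ has kernel $\BR\gamma'$.
\end{itemize}
Then {\rm(R2)} holds.
\end{proposition}

\begin{proof}
By symmetry and uniqueness it suffices to consider one $p$. Lemma \ref{le:profile} shows that $V=V_p$ takes values in $\mathcal C$. We restrict $F$ to $\Pi$, which does not change $f$ on $\mathcal C$. Norms are taken in $L^2(\BR)$, and $q$ is the step function equal to $q^\pm$ for $\pm z>0$.

\emph{Step 1: removing the tail.} The tail of $\bar V$ need not have finite energy. Let $\chi$ be smooth, equal to $0$ for $|z|\le1$ and to $1$ for $|z|\ge2$. Put $\mathcal T=\chi(\bar V-q)$ and $V^\sharp=V-\mathcal T$. By \eqref{beta}, $|\mathcal T|\le Ce^{-c\tau}$ for $\tau\ge0$. By \eqref{Vbound} and parabolic regularity, $X=\|V^\sharp-q\|$ and $E=\CE_\BR(V^\sharp)$ are finite. We have
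\[
\pa_\tau V^\sharp=\pa_z^2V^\sharp-f(V^\sharp)+\mathcal F.
\]
For $|z|\le2$ the forcing $\mathcal F$ is $O(e^{-c\tau})$. For $|z|\ge2$,
\[
\mathcal F=\pa_z^2\mathcal T+f(q+\mathcal T)-f(q)-f(V^\sharp+\mathcal T)+f(V^\sharp).
\]
Hence $\|\mathcal F\|\le Ce^{-c\tau}(1+X)$. With $D=\|\pa_z^2V^\sharp-f(V^\sharp)\|^2$,
\begin{equation}\label{dissip}
E'\le-\tfrac12D+\tfrac12\|\mathcal F\|^2,\qquad X'\le\sqrt D+\|\mathcal F\|.
\end{equation}
It follows that $J=1+E+e^{-c\tau}X^2$ satisfies $J'\le Ce^{-c\tau}J$, so $J$ is bounded. Thus $\|\mathcal F\|$ decays exponentially. Moreover, $E$ has a limit $E_\infty$, and $E\ge E_\infty-Ce^{-c\tau}$.

\emph{Step 2: $E-E_\infty\le CD$ for large $\tau$.} If this fails, there are $\tau_j\to\infty$ with $E-E_\infty>jD$ at $\tau_j$. In particular $D(\tau_j)\to0$.

For $z_1<\dots<z_k$, divide $\BR$ into intervals $I_i\ni z_i$ at the midpoints $(z_i+z_{i+1})/2$. Define the chain
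\[
\gamma_{\mathbf z}(z)=\gamma\big((-1)^{i-1}(z-z_i)\big)\quad\text{for }z\in I_i.
\]
Neighboring pieces are mirror images, so the chain is continuous. Each piece is a part of $\gamma$, and therefore
\begin{equation}\label{chain}
\CE_\BR(\gamma_{\mathbf z})\le k\sigma.
\end{equation}

We use the usual decomposition of an almost critical sequence. By the energy bound, $V^\sharp(\tau_j)$ is close to $q^\pm$ outside a bounded number of unit intervals. Translates centered at these intervals converge to solutions of finite energy in $\mathcal C$, which are described by (C2). Between them, the strict convexity of $F$ near $q^\pm$ gives smallness in $H^1$. Thus, along a subsequence,
\[
\phi=V^\sharp(\tau_j)-\gamma_{\mathbf z}\to0\ \text{ in }H^1,\qquad z_{i+1}-z_i\to\infty,
\]
for a fixed odd $k$ and suitable $\mathbf z=\mathbf z^j$. In particular, $E_\infty=k\sigma$.

We adjust $\mathbf z$ so that it locally minimizes $\|\phi\|$. Since the chain is continuous, this gives $\int_{I_i}\phi\cdot\gamma_{\mathbf z}'=0$ for each $i$. By (C1), (C2) and minimality, the second variation at $\gamma$ is coercive on the orthogonal complement of $\gamma'$. By a partition of unity, the second variation at $\gamma_{\mathbf z}$ in the direction $\phi$ is then at least $c\|\phi\|_{H^1}^2$ for large $j$. Taylor expansion at $V^\sharp$ and \eqref{chain} yield
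\[
E_\infty\ge\CE_\BR(\gamma_{\mathbf z})\ge E-\sqrt D\,\|\phi\|+c\|\phi\|_{H^1}^2\ge E-CD.
\]
This is a contradiction.

\emph{Step 3: convergence.} By Step 2 and \eqref{dissip}, both $|E-E_\infty|$ and $\int_\tau^\infty D$ decay exponentially. Hence $V^\sharp$ converges exponentially in $L^2$. The limit is a stationary solution of finite energy in $\mathcal C$ joining $q^-$ to $q^+$, so it is a translate of $\gamma$. Since $\pa_zV^\sharp$ is bounded, the convergence is also exponential in $L^\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{th4}}
We first check (F1) and (F2). The growth condition is clear in all three cases.

(i) Take $G=SO(n)$. The wells are the spheres of radii $a$ and $b$, and $S$ is the sphere of radius $r_*=\sqrt{(a^2+b^2)/2}$. The flow is radial, with $W^-=\{0<|u|<r_*\}$, $W^0=S$ and $W^+=\{|u|>r_*\}$. The Hessian is nondegenerate in the radial direction on the three spheres, and $\mu=\infty$. Put $s(u)=|u|$.

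(ii) Take $G=SO(k)\times SO(k)$, acting on the left and on the right. The flow preserves the singular vectors, and each singular value solves $\dot s=s-s^3$. Thus $W^\pm=\{\pm\det A>0\}$, $W^0$ is the set of matrices of rank $k-1$, and $S$ is the orbit of $p=\operatorname{diag}(1,\dots,1,0)$. We have
\[
D^2F(p)M=Mp+pM^{\mathsf T}p+pM-M.
\]
This is $-1$ on the last diagonal entry, $0$ on $T_pS$, and $2$ on symmetric matrices in the upper $(k-1)\times(k-1)$ block. At the wells the normal eigenvalue is $2$. Let $s(A)$ be the smallest singular value multiplied by the sign of $\det A$. It is the signed distance to $\{\det A=0\}$.

(iii) Take $G=SO(3)$. At a critical point all eigenvalues of $Q$ solve one quadratic equation. So $Q=r\sqrt{3/2}\,(\omega\otimes\omega-I/3)$ with $r\in\BR$ and $|\omega|=1$. On this line $F=\frac12r^2(1-r)^2$. The critical set therefore consists of $N^-=\{0\}$, $S=\{r=\frac12\}$ and $N^+=\{r=1\}$. The Hessian at $0$ is the identity. Its radial eigenvalue is $-\frac12$ on $S$ and $1$ on $N^+$, and its eigenvalue in the two biaxial directions is $9r$. Every trajectory converges to one of the three critical manifolds. Put $s(Q)=|Q|$.

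In all cases $\alpha_*=1$, $S$ is one orbit, and the closure of the unstable curve of $p$ is a straight segment $\mathcal C$. The function $s$ is $1$-Lipschitz, takes constant values $s_\pm$ on $N^\pm$, and is an arclength parameter on $\mathcal C$. Moreover $F\ge F_0(s)$ with equality on $\mathcal C$, where $F_0$ is respectively
\[
\tfrac14(s^2-a^2)^2(s^2-b^2)^2,\qquad\tfrac14(1-s^2)^2,\qquad\tfrac12s^2(1-s)^2.
\]
In (iii) this is the inequality $\sqrt6\operatorname{tr}Q^3\le|Q|^3$. Hence $\sigma=\int_{s_-}^{s_+}\sqrt{2F_0}$, and the scalar heteroclinic in $\mathcal C$ is a minimal connection. Conditions (C1) and (C2) are now the elementary properties of a scalar double well, so (R2) holds.

Equality in the energy bound forces a minimal connection to have Euclidean length $s_+-s_-$. The pairs in $N^-\times N^+$ at distance at most $s_+-s_-$ are respectively
\[
(a\omega,b\omega),\qquad\big(A(I-2\omega\otimes\omega),A\big),\qquad(0,Q),\qquad\text{where }|\omega|=1.
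\]
In each case they form one orbit, which contains the ends of $\mathcal C$. This proves (G).

It remains to discuss genericity. In (iii), $W^0$ is closed and the three sets $W^-,W^0,W^+$ cover the space. Admissible data are then open and dense by Thom's transversality theorem. In (ii), admissibility means that $0$ is a regular value of $\det g$. This is an open dense condition for $m\le3$, because the matrices of rank at most $k-2$ have codimension $4$.

In (i), consider the open dense set of maps $g$ that are transversal to $S$ and have $0$ as a regular value. Such a map is admissible except at its zeros, which form a submanifold of codimension $n$ inside $\{|g|<r_*\}$. We include the zeros in $\Omega_0^-$. They affect only the proof of Proposition \ref{pr:init}.

Near the origin, $f(u)=-\lambda_0u+O(|u|^3)$ with $\lambda_0>0$. Hence \eqref{ode1} and \eqref{ode2} hold near the zeros with $|g(x_1)|$ and $\lambda_0$ in place of $|d|$ and $\lambda$. The proof is Steps 2 and 4 of the Appendix, with the constant trajectory $\phi=0$. At time $\tau_1$ the trajectories lie in a fixed annulus contained in $W^-$. Proposition \ref{pr:outer} then gives \eqref{bulk} with $b=CL\ve^2|g|^{-2}$ on $\{|g|\ge\ve R\}$, and there
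\[
\int b^2\ve^{-2}\le CL^2R^{-2}\int_{|g|\ge\ve R}|g|^{-2}\to0.
\]
On $\{|g|\le\ve R\}$ we have $h^\ve\le C\ve^{-2}$, which contributes $C\ve^{n-2}R^n$ to $H^\ve(0)$. This is $o(1)$ for $n\ge3$ and $o(\ve^{-1})$ for $n=2$. Finally, $|\nabla u_0|\le C/|g|$ is square integrable for $n\ge3$, and it contributes $O(|\log\ve|)$ for $n=2$. So Proposition \ref{pr:init} remains true for $n\ge3$, and its first assertion remains true for $n=2$. The rest of the argument is unchanged.\qed

\appendix
\section{The proof of Lemma \ref{le:ode}}\label{app}

Fix $\alpha'\in(\alpha,\alpha_*)$ and put $\mu'=\alpha'\lambda<\lambda$. Let $\phi(\tau)=\Phi_\tau(g(x_0))$, $e_p=\beta_p'(0)$ and $\mathcal A(\tau)=D^2F(\phi(\tau))$. By \eqref{stable},
\[
|\phi-p|+|\mathcal A-D^2F(p)|\le Ce^{-\mu'\tau}.
\]

\emph{Step 1: the linearized flow.} The propagator $M(\tau,s)$ of $\dot\zeta=-\mathcal A\zeta$ satisfies $|M(\tau,s)|\le Ce^{\lambda(\tau-s)}$. The matrix $D^2F(p)+\lambda$ has kernel $\BR e_p$, and its other eigenvalues are at least $\lambda>\mu'$. Duhamel's formula therefore gives
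\[
e^{-\lambda\tau}M(\tau,0)=e_p\otimes\mathfrak a+O(e^{-\mu'\tau}),
\]
with a vector $\mathfrak a$ depending continuously on $x_0$.

We have $\mathfrak a\ne0$. Indeed, for large $s$ the vector $\lim_\tau e^{-\lambda(\tau-s)}M(\tau,s)e_p$ is close to $e_p$, and $M(s,0)$ is invertible. Also $\mathfrak a\perp T_{g(x_0)}W^0$, because $M(\tau,0)$ maps this space to $T_{\phi(\tau)}W^0$, which tends to $e_p^\perp$. By transversality, $Dg(x_0)^{\mathsf T}\mathfrak a=c_*\nu$ with $c_*>0$, for one of the two unit normals $\nu$. Step 4 shows that this normal points into $\Omega_0^+$. With $h=x-x_0$, we obtain
\begin{equation}\label{linear}
\big|M(\tau,0)Dg(x_0)h-c_*e^{\lambda\tau}(\nu\cdot h)e_p\big|\le C|h|e^{(\lambda-\mu')\tau}.
\end{equation}

\emph{Step 2: before the trajectory leaves the saddle.} Let $\eta_0>0$ be small, put $c_0=\eta_0/4$, and take $d_0<\eta_0$. Define $\tau_1\in(0,\infty]$ by $|d|e^{\lambda\tau_1}=\eta_0$. For $\tau\le\tau_1$ we have $\ell(\tau)\approx e^{-\lambda\tau}$, and $|x-x_1|\le c_0\ell(\tau)$ implies $|h|e^{\lambda\tau}\le2\eta_0$.

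The difference $b_1(s)=\bar v(x,s)-\phi(s)$ satisfies $|b_1|'\le(\lambda+Ce^{-\mu's}+C|b_1|)|b_1|$. By continuation, for small $\eta_0$ and $s\le\tau$,
\[
|b_1(s)|\le C|h|e^{\lambda s},\qquad\Lambda(\bar v(x,s))\le\lambda+Ce^{-\mu's}+C|h|e^{\lambda s}.
\]
The excess over $\lambda$ has bounded integral. This proves the second bound in \eqref{ode1}, and the first for $k=1$. For $k\ge2$, the derivative $\nabla^k\bar v$ solves the linearized equation with a source of size $Ce^{k\lambda s}$, by induction. Hence $|\nabla^k\bar v|\le Ce^{k\lambda\tau}$. The same argument applies to $\bar w$, which is the reaction flow of the datum $\beta_p(c_*\nu\cdot h)$.

\emph{Step 3: comparison.} Put $b_2=\bar w-p$, and subtract the linear parts:
\[
\tilde b_1=b_1-M(s,0)Dg(x_0)h,\qquad\tilde b_2=b_2-c_*e^{\lambda s}(\nu\cdot h)e_p,\qquad\zeta=\tilde b_1-\tilde b_2.
\]
With $\mathcal N(u,b)=f(u+b)-f(u)-Df(u)b$, we find
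\[
\dot\zeta+\mathcal A\zeta=(D^2F(p)-\mathcal A)\tilde b_2-\mathcal N(\phi,b_1)+\mathcal N(p,b_2).
\]
We have $|\tilde b_2|\le C|h|^2e^{2\lambda s}$ and
\[
|\mathcal N(\phi,b_1)-\mathcal N(p,b_2)|\le C|\phi-p||b_1|^2+C(|b_1|+|b_2|)|b_1-b_2|.
\]
By \eqref{linear}, $|b_1-b_2|\le|\zeta|+C|h|e^{(\lambda-\mu')s}$. Therefore
\[
|\dot\zeta+\mathcal A\zeta|\le C|h|e^{\lambda s}|\zeta|+C|h|^2e^{(2\lambda-\mu')s},\qquad|\zeta(0)|\le C|h|^2.
\]
Gronwall's inequality gives $|\zeta(\tau)|\le C|h|^2e^{(2\lambda-\mu')\tau}$. Consequently
\begin{equation}\label{C0}
|\bar v-\bar w|\le Ce^{-\mu'\tau}\le C\ell(\tau)^{\alpha'}\quad\text{for }\tau\le\tau_1.
\end{equation}

\emph{Step 4: after the trajectory leaves the saddle.} For $\tau\ge\tau_1$ we have $\ell(\tau)\approx|d|$ and $|x-x_1|\le c_0\ell(\tau_1)\le|d|/2$. So $\bar w(x,\tau_1)$ lies in a fixed compact subset of $W^\pm$, the sign being that of $d$. By \eqref{C0}, the segment from $\bar w(x,\tau_1)$ to $\bar v(x,\tau_1)$ lies in a slightly larger compact subset, once $d_0$ is small. The constants $\eta_0$ and $d_0$ can be fixed using one value of $\alpha'$.

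We compose with $\Phi_{\tau-\tau_1}$ and use \eqref{basin}, together with the integrability of $\Lambda$ along these trajectories. This extends \eqref{ode1} and the bound $|\bar v-\bar w|\le C\ell^{\alpha'}$ to all $\tau$, and it proves \eqref{ode2}. Interpolating the last bound with \eqref{ode1} for large $k$, on the ball of radius $c_0\ell(\tau)$, gives \eqref{ode3}. At distance at least $d_0$ the initial values lie in compact subsets of $W^\pm$, and \eqref{basin} applies directly.\qed

\end{document}
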